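\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\B}[1]{\dot B^{-1+\frac dp}_{p,#1}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Inhomogeneous Navier--Stokes equations with bounded density]
{The wellposedness threshold for the incompressible inhomogeneous Navier--Stokes system with bounded density}
\author{Claude}
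\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and uniqueness for the $d$-dimensional incompressible inhomogeneous Navier--Stokes equations with bounded density and with initial momentum in $\B r(\R^d)$, for every $p\in(d,\infty)$. The data are either small, or satisfy a nonlinear smallness condition which allows a large vertical component. Uniqueness requires no regularity beyond the critical one. For small data and large $p$, the density only has to satisfy $\|\rho_0-1\|_{L^\infty}\le c/p$. We show that the order $1/p$ is optimal: above this threshold, uniqueness fails in Serrin's class, and small smooth data generate arbitrarily large solutions. In particular, the Koch--Tataru estimate is false for bounded densities, however close to a constant. Finally, for every $p>2$, large variations of the density cause norm inflation.
\end{abstract}

\maketitle

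\section{Introduction}

This paper deals with the Cauchy problem in $\R^d$, $d\ge2$, for
\begin{equation}\label{INS}
\left\{\begin{array}{l}
\pa_t\rho+\dive(\rho u)=0,\\
\pa_t(\rho u)+\dive(\rho u\otimes u)-\Delta u+\na\Pi=0,\\
\dive u=0,\\
(\rho,\PP(\rho u))|_{t=0}=(\rho_0,m_0).
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u=(u^h,u^d)$ and the pressure $\Pi$. The viscosity has been scaled to $1$, and $\PP$ is the Leray projector. We write $a=\rho-1$. The function $a_0$ is only assumed to be bounded, as is the case for a mixture of immiscible fluids. The system is invariant under $(\rho,u)\mapsto(\rho(\ell^2t,\ell x),\ell u(\ell^2t,\ell x))$, and $L^\infty\times\B r$ is critical for this scaling.

Global weak solutions of finite energy are constructed in Lions' book \cite{Lions}. Wellposedness in critical spaces goes back to Danchin \cite{D}, and was extended to some discontinuous densities by Danchin and Mucha \cite{DM}. Huang, Paicu and Zhang \cite{HPZ} treated $a_0\in L^\infty$ and $u_0\in\B r$ with $1<p<d$ and $1<r<\infty$. They obtained a global solution under the condition
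\begin{equation}\label{HPZ}
\bigl(\|a_0\|_{L^\infty}+\|u_0^h\|_{\B r}\bigr)\exp\bigl(C_r\|u_0^d\|_{\B r}^{2r}\bigr)\le c_0,
\end{equation}
and they proved its uniqueness when, in addition, $u_0\in\dot B^{-1+\frac dp+\ep}_{p,r}$.

Danchin and Wang \cite{DW} proved uniqueness at critical regularity for $r=1$, when $d=2$ and $p<2$, or $d=3$ and $p\le2$. In spaces built on $L^2$ the density may vary widely. This was shown for $u_0\in L^2(\R^2)$, and for $u_0$ small in $\dot B^{1/2}_{2,r}(\R^3)$, in \cite{Z,HSWZ,AGZ,HSWZZ}. Hao, Shao, Wei, Zhang and Zhang \cite{HSWZZ} reached negative regularity indices by placing the hypothesis on the momentum $m_0=\PP(\rho_0u_0)$. For $d=3$ and $\|a_0\|_{L^\infty}+\|m_0\|_{\B\infty}$ small, they proved global existence for $3<p<\infty$ and uniqueness for $3<p<6$. For $p\ge6$ they obtained weak--strong uniqueness when the energy is finite.

For constant density, the endpoint of this scale is the theorem of Koch and Tataru \cite{KT}: small data in $BMO^{-1}$ generate a global solution, and $t^{1/2}\|u(t)\|_{L^\infty}\le C\|u_0\|_{BMO^{-1}}$. For variable density, Danchin and Vasilyev \cite{DV} proved existence in a subspace of $BMO^{-1}$. Hu, Nguyen, Shao, Wei, Zhang and Zhang \cite{HN} proved global existence when $\|a_0\|_{L^\infty}+\|u_0\|_{BMO^{-1}}$ is small in terms of $\|u_0\|_{L^2}+\|\rho_0\|_{C^2}$. They ask whether this dependence can be removed.

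We shall prove wellposedness for all finite $p$, determine the order of the admissible density fluctuation as $p\to\infty$, and show that the endpoint estimate fails.

\begin{defi}\label{weak}
A weak solution of \eqref{INS} on $[0,T)$ is a pair $(\rho,u)$ with $\|a\|_{L^\infty}\le\|a_0\|_{L^\infty}$, $u\in L^2_{loc}([0,T)\times\R^d)$ and $\dive u=0$, such that
\begin{gather*}
\iint\rho(\pa_t\phi+u\cdot\na\phi)\,dx\,dt+\int\rho_0\phi(0)\,dx=0,\\
\iint\bigl(\rho u\cdot\pa_t\Phi+\rho u\otimes u:\na\Phi+u\cdot\Delta\Phi\bigr)\,dx\,dt+\langle m_0,\Phi(0)\rangle=0
\end{gather*}
for all $\phi,\Phi\in C_c^\infty([0,T)\times\R^d)$ with $\dive\Phi=0$. If $m_0=\PP(\rho_0u_0)$ with $u_0\in L^2$ solenoidal, we say that the solution has finite energy when $u\in L^\infty_T(L^2)\cap L^2_{loc}([0,T);H^1)$ and, for a.e.\ $t$,
\[
\|\sqrt\rho\,u(t)\|_{L^2}^2+2\int_0^t\|\na u\|_{L^2}^2\,dt'\le\|\sqrt{\rho_0}\,u_0\|_{L^2}^2 .
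\]
\end{defi}

For $d<p<\infty$, define $s\in(2,\infty)$ by $\frac2s+\frac dp=1$. For $\sigma\in\{s,2s\}$, we use the scaling invariant norms
\begin{align*}
\|u\|_{X^\sigma_T}&=\sup_{0<t\le T}t^{\frac1s-\frac1\sigma}\|u\|_{L^\sigma(t/2,t;L^p)},\\
\|u\|_{Y_T}&=\|t(\pa_tu,\na^2u)\|_{X^{2s}_T}+\sup_{0<t\le T}\Bigl(t^{\frac1s}\|(u,t^{\frac12}\na u)\|_{L^p}+t^{\frac12}\|(u,t^{\frac12}\na u)\|_{L^\infty}\Bigr).
\end{align*}
The space $X^s_T$ contains $X^{2s}_T$ and Serrin's class $L^s_T(L^p)$. Our first result is the following.

\begin{thm}\label{thm1}
Let $d<p<\infty$ and $1\le r<\infty$. Set $\delta_p=c_d(p-d)/p^2$, where $c_d>0$ is a suitable constant depending only on $d$. There are positive constants $c_0,C_r,C,\ep_0$, depending only on $d,p,r$, with the following property. Let $a_0\in L^\infty$, and let $m_0\in\B\infty$ be solenoidal. Assume that either
\begin{equation}\label{small1}
\|a_0\|_{L^\infty}\le\delta_p\quad\text{and}\quad\eta:=\|m_0\|_{\B\infty}\le c_0,
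\end{equation}
or
\begin{equation}\label{small2}
\eta:=\bigl(\|a_0\|_{L^\infty}+\|m_0^h\|_{\B\infty}\bigr)\exp\Bigl(C_r\|m_0^d\|_{\B r}^{\max(r,2)}\Bigr)\le c_0 .
\end{equation}
Then \eqref{INS} has a global weak solution with $u\in Y_\infty$. It satisfies
\begin{equation}\label{bounds}
\|u\|_{Y_\infty}\le C\eta\ \text{ under \eqref{small1}},\qquad
\|u-e^{t\Delta}m_0\|_{X^{2s}_\infty}\le C\eta^{\frac dp}\ \text{ under \eqref{small2}}.
\end{equation}
On every finite interval $[0,T)$, it is the only weak solution such that
\begin{equation}\label{class}
u\in X^s_T\quad\text{and}\quad\lim_{t\to0}\|u\|_{X^s_t}\le\ep_0 .
\end{equation}
\end{thm}

When $p<d$, the space $\B r$ embeds in the Lorentz space $L^{d,r}$. The next statement therefore contains the data considered in \cite{HPZ}.

\begin{cor}\label{cor}
Let $1\le r<\infty$ and $d<q<\infty$. There are $c_0,C_r>0$ such that, if $u_0\in L^{d,r}$ is solenoidal and
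\[
\bigl(\|a_0\|_{L^\infty}+\|u_0^h\|_{L^{d,r}}\bigr)\exp\bigl(C_r\|u_0^d\|_{L^{d,r}}^{\max(r,2)}\bigr)\le c_0,
\]
then Theorem \ref{thm1} applies, with exponent $q$, to $m_0=\PP(\rho_0u_0)$. In particular, after adjusting the constants in \eqref{HPZ}, the solution of \cite[Theorem 1.1]{HPZ} is unique without any additional regularity of the data.
\end{cor}

\begin{rmk}
For $d=3$, small data and a density fluctuation of unspecified small size, existence and the case $p<6$ of uniqueness are due to \cite{HSWZZ}. We follow that paper in working with the equation of $\PP(\rho u)$. The new points in Theorem \ref{thm1} are uniqueness for all $p$ and $d$, the large vertical component in this range, and the size of $\delta_p$. Estimating the difference of two densities by duality along the flow is an idea used in \cite{HSWZ,HSWZZ}. What removes the restriction $p<6$ is Proposition \ref{prop-diff}, which puts the equation for the difference of two velocities in conservative form.
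\end{rmk}

For $p\ge2d$ we have $\delta_p\ge c_d/(2p)$. The second result shows that both conclusions of Theorem \ref{thm1} fail when this bound is exceeded by a constant factor.

\begin{thm}\label{thm2}
There is a constant $C_d$ such that the following holds whenever $0<\delta\le1/C_d$ and $C_d/\delta\le p<\infty$.

\noindent{\rm(1)} There is a smooth $\rho_0$ with $\|a_0\|_{L^\infty}\le\delta$ for which \eqref{INS} has a weak solution on $[0,1)$ with
\[
m_0=0,\qquad u|_{t=0}=0,\qquad u\in L^\infty(0,1;L^p\cap W^{1,\infty}),\qquad u\not\equiv0 .
\]

\noindent{\rm(2)} For every $N\ge1$, there are $t_0\in(0,1/N)$ and $a_0,u_0\in C_c^\infty$ with $\|a_0\|_{L^\infty}\le\delta$, $\dive u_0=0$ and
\begin{equation}\label{tiny}
\|u_0\|_{\B1}+\|\rho_0u_0\|_{\B1}\le1/N,
\end{equation}
such that every finite energy solution satisfies $t^{1/2}\|u(t)\|_{L^\infty}\ge N$ for a.e.\ $t\in(t_0,2t_0)$.
\end{thm}

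\begin{rmk}
Since $\B1\subset BMO^{-1}$, part (2) shows that the Koch--Tataru estimate is false on every $L^\infty$ neighborhood of the constant density. Hence an unconditional version of \cite{HN} cannot come with that estimate. We do not claim that global solutions fail to exist for these data. Finite energy solutions do exist, by \cite{Lions}.
\end{rmk}

\begin{rmk}
For constant density, uniqueness holds in $L^s_T(L^p)$ for all $d<p<\infty$ \cite{FJR}. The solution in part (1) has infinite energy and is driven by the pressure, like Serrin's potential flows \cite{S}. Unlike those flows, it decays at infinity. The nonuniqueness result of \cite{Li} is of a different kind: there the densities lie in $L^q$ with $q$ close to $1$.
\end{rmk}

The last result shows that some restriction on the density is needed as soon as $p>2$.

\begin{thm}\label{thm3}
Let $2<p<\infty$. There is $\rho_*>0$ such that, for every $N\ge1$, there are $t_0\in(0,1/N)$ and $a_0,u_0\in C_c^\infty$ with $\rho_*\le\rho_0\le2$, $\dive u_0=0$ and \eqref{tiny}, for which every finite energy solution satisfies, for a.e.\ $t\in(t_0,2t_0)$,
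\[
\|u(t)\|_{\B\infty}\ge N\quad\text{if }p\le d,\qquad t^{\frac12(1-\frac dp)}\|u(t)\|_{L^p}\ge N\quad\text{if }p>d .
\]
\end{thm}

\begin{rmk}
In $\R^3$ this is norm inflation, in the sense of Bourgain and Pavlovi\'c \cite{BP}, in $\dot B^{-1+3/p}_{p,r}$ for $2<p\le3$ and in Kato's space $L^3$. The condition $p>2$ is optimal there. Indeed, Abidi, Gui and Zhang \cite{AGZ} proved that smallness in $\dot B^{1/2}_{2,\infty}$ is propagated for any density bounded from above and below.
\end{rmk}

\noindent{\bf The organization of the paper.} Section \ref{sec2} contains the linear estimates and the existence part of Theorem \ref{thm1}. Uniqueness and Corollary \ref{cor} are proved in Section \ref{sec3}. Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{sec4}. The appendix lists the facts on Besov spaces that we use.

\medskip
\noindent{\bf Notation.} We set $\dive(f\otimes g)=\sum_j\pa_j(f^jg)$ and $f\otimes g:\na\Phi=g\cdot(f\cdot\na)\Phi$. The letter $C_d$ denotes constants depending only on $d$. In Sections \ref{sec2} and \ref{sec3}, $C$ may also depend on $p$ and $r$.

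\section{Proof of the existence part of Theorem \ref{thm1}}\label{sec2}

We introduce the operators
\[
\cC f(t)=\int_0^te^{(t-t')\Delta}\PP f(t')\,dt',\qquad\cA f=\pa_t\cC f=\PP f+\Delta\cC f,\qquad\cB F=\cC\dive F .
\]
The kernel of $e^{t\Delta}\PP\na$ is bounded by $C(\sqrt t+|x|)^{-d-1}$. Hence
\begin{equation}\label{kernel}
\|e^{t\Delta}\PP\na f\|_{L^{q_2}}\le Ct^{-\frac12-\frac d2(\frac1{q_1}-\frac1{q_2})}\|f\|_{L^{q_1}},\qquad1\le q_1\le q_2\le\infty .
\end{equation}
Note that $\frac12+\frac d{2p}=1-\frac1s$. Since $s>2$, summation over dyadic time intervals gives
\begin{equation}\label{dyadic}
\begin{gathered}
\int_0^t\|f\|_{L^p}\,dt'\le4t^{1-\frac1s}\|f\|_{X^s_t},\qquad
\int_0^t\|f\|_{L^p}^2\,dt'\le Ct^{1-\frac2s}\|f\|_{X^s_t}^2,\\
\int_0^tt'^{-\frac12}\|f\|_{L^p}\,dt'\le Ct^{\frac12-\frac1s}\|f\|_{X^s_t}.
\end{gathered}
\end{equation}
We also set $\|f\|_{M_T}=\sup_{0<t\le T}\|f\|_{L^2(t/2,t;L^\infty)}$.

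\begin{lem}\label{lem1}
Let $\sigma\in\{s,2s\}$ and $T\in(0,\infty]$. The norm of $\cA$ on $L^\sigma_T(L^p)$ and on $X^\sigma_T$ is at most $C_dsp$. Moreover,
\begin{equation}\label{bilinear}
\|\cB(f\otimes g)\|_{X^\sigma_T}+\|\cB(g\otimes f)\|_{X^\sigma_T}\le C\min\bigl(\|f\|_{X^s_T},\|f\|_{M_T}\bigr)\|g\|_{X^\sigma_T}.
\end{equation}
\end{lem}

\begin{proof}
Since $\Delta\PP=\Delta-\na\dive$, the operator $\cA-\PP$ is a matrix of combinations of the operators $f\mapsto\int_0^t\pa_i\pa_je^{(t-t')\Delta}f\,dt'$. These are parabolic Calder\'on--Zygmund operators, so their norms on $L^p(\R^{1+d})$ are at most $C_dp$. The same bound holds for $\PP$ on $L^p(\R^d)$.

We next use the theorem of Benedek, Calder\'on and Panzone \cite[Theorem 5.6.1]{G}. It states that a convolution in time which has norm $B_1$ on $L^p(\R;L^p)$, and whose operator valued kernel satisfies H\"ormander's condition with constant $B_2$, has norm at most $C\sigma(B_1+B_2)$ on $L^\sigma(\R;L^p)$ for $\sigma\ge2$, with $C$ absolute. Here $B_2\le C_d$, because $\|\pa_t\na^2e^{t\Delta}\|_{L^p\to L^p}\le C_dt^{-2}$. This gives the bound on $L^\sigma_T(L^p)$.

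To estimate $\cA f$ on $(t/2,t)$, split $f$ at time $t/4$. The bound just proved handles the later part. By \eqref{dyadic}, the earlier part contributes at most $C_dt^{-1}\int_0^{t/4}\|f\|_{L^p}\le C_dt^{-1/s}\|f\|_{X^s_T}$ in $L^p$. This gives the bound on $X^\sigma_T$.

For \eqref{bilinear}, let $(s_1,p_1)$ be $(s,p)$ or $(2,\infty)$. By \eqref{kernel}, we must estimate the convolution of $t^{-1+1/s_1}$ with $\|f\|_{L^{p_1}}\|g\|_{L^p}$. We split again at $t/4$. For the later part we use the Hardy--Littlewood--Sobolev inequality, which applies because $\frac1{s_1}+\frac1\sigma<1$. The earlier part is bounded by $Ct^{-1+1/s_1}\int_0^{t/4}\|f\|_{L^{p_1}}\|g\|_{L^p}$. By dyadic summation, this is at most $Ct^{-1/s}$ times the product of the norms.
\end{proof}

As $sp=2p^2/(p-d)$, we can now fix $c_d$ so that $\delta_p\le\frac12$ and
\begin{equation}\label{quarter}
\delta_p\|\cA\|\le\tfrac14\quad\text{in each of the spaces of Lemma \ref{lem1}.}
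\end{equation}
We shall also use the following form of Duhamel's formula.

\begin{lem}\label{lem2}
Let $T<\infty$, $v,F_0\in X^s_T$ with $\dive v=0$, and $F_1\in L^1_T(L^{p/2})$. Then $v=-\cA F_0-\cB F_1$ if and only if
\[
\iint\bigl((v+F_0)\cdot\pa_t\Phi+F_1:\na\Phi+v\cdot\Delta\Phi\bigr)\,dx\,dt=0
\]
for all solenoidal $\Phi\in C_c^\infty([0,T)\times\R^d)$.
\end{lem}

\begin{proof}
By density one may take $\Phi=\PP\phi$ with $\phi\in C_c^\infty$. The identity then says that $z=v+\PP F_0\in L^1_T(L^p)$ solves $\pa_tz-\Delta z=-\Delta\PP F_0-\PP\dive F_1$ with zero initial value. The only such solution is $z=-\Delta\cC F_0-\cB F_1$.
\end{proof}

The next two lemmas give the regularity of solutions for positive time. On the time interval $(0,1)$, put
\[
\|y\|_E=\|(\pa_ty,\na^2y)\|_{L^{2s}(L^p)}+\|y\|_{L^\infty(W^{1,p}\cap W^{1,\infty})}.
\]

\begin{lem}\label{lem3}
Let $\|a\|_{L^\infty}\le\delta_p$, $\rho=1+a$, $\|w\|_{L^{2s}(0,1;L^p+L^\infty)}\le K$ and $f\in L^{2s}(0,1;L^p)$. There is a unique solenoidal $y\in E$ with $y(0)=0$ and
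\[
\PP\bigl(\rho(\pa_ty+w\cdot\na y)\bigr)-\Delta y=\PP f .
\]
It satisfies $\|y\|_E\le C(K)\|f\|_{L^{2s}(L^p)}$, with $C(K)$ nondecreasing in $K$.
\end{lem}

\begin{proof}
The problem amounts to $y=\cC h$, where
\begin{equation}\label{heq}
h=f-a\cA h-\rho w\cdot\na\cC h .
\end{equation}
Let $\|h\|_\lambda=\|e^{-\lambda t}h\|_{L^{2s}(0,1;L^p)}$. The weight $e^{-2s\lambda t}$ is a positive superposition of indicator functions of intervals $(0,T)$. Hence \eqref{quarter} also holds for $\|\cdot\|_\lambda$. For $t\le1$,
\[
\|\cC h(t)\|_{W^{1,p}\cap W^{1,\infty}}\le C\int_0^t(t-t')^{-1+\frac1s}\|h(t')\|_{L^p}\,dt' .
\]
The norm of $t^{-1+1/s}e^{-\lambda t}$ in $L^{(2s)'}(\R^+)$ is $C\lambda^{-1/(2s)}$. Therefore
\[
\|a\cA h+\rho w\cdot\na\cC h\|_\lambda\le\bigl(\tfrac14+CK\lambda^{-\frac1{2s}}\bigr)\|h\|_\lambda .
\]
For $\lambda$ large in terms of $K$, a Neumann series solves \eqref{heq}. The bound for $y$ follows from Lemma \ref{lem1} and the estimate for $\cC h$.
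\end{proof}

\begin{lem}\label{lem4}
Let $w,u\in X^{2s}_\infty$ be solenoidal and let $\|a\|_{L^\infty}\le\delta_p$. Assume that, in the weak sense for $t>0$,
\begin{equation}\label{lin}
\pa_t\rho+\dive(\rho w)=0,\qquad\pa_t(\rho u)+\dive(\rho w\otimes u)-\Delta u+\na\Pi=0 .
\end{equation}
Then $\|u\|_{Y_T}\le\Gamma(\|w\|_{X^{2s}_T})\|u\|_{X^{2s}_T}$ for all $T$, where $\Gamma$ is a nondecreasing function depending only on $d$ and $p$.
\end{lem}

\begin{proof}
By scaling, it suffices to estimate $u$ on $(1/2,1)$ in terms of the norms on $(1/4,1)$. Let $\theta(t)$ be smooth, equal to $0$ for $t\le1/4$ and to $1$ for $t\ge1/2$. Let $y$ be given by Lemma \ref{lem3}, with $f=\theta'\rho u$ and drift $w\mathbf 1_{t>1/4}$. Then $y$ vanishes for $t\le1/4$.

By the first equation of \eqref{lin}, $\rho(\pa_ty+w\cdot\na y)=\pa_t(\rho y)+\dive(\rho w\otimes y)$. So $y$ and $\theta u$ solve the second equation of \eqref{lin} with the same source $f$. By Lemma \ref{lem2}, their difference $e$ satisfies $e=-\cA(ae)-\cB(\rho w\otimes e)$. By \eqref{kernel} and Young's inequality,
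\[
\|e\|_\lambda\le\bigl(\tfrac14+C\lambda^{-\frac1{2s}}\|w\|_{L^{2s}(1/4,1;L^p)}\bigr)\|e\|_\lambda .
\]
Taking $\lambda$ large gives $e=0$. Thus $u=y$ on $(1/2,1)$.
\end{proof}

Let $u_L=e^{t\Delta}m_0$. The following proposition isolates the role of the smallness conditions. The convection of the free solution is treated as a small source term, as in \cite{CG}. The smallness of $\pa_du_L^d=-\dive_hu_L^h$ is used as in \cite{HPZ}.

\begin{prop}\label{prop-free}
Assume \eqref{small1} or \eqref{small2}, with $c_0$ small and $C_r$ large. There are times $0=T_0<T_1<\dots<T_N=\infty$ and a number $S\ge0$ with the following properties. Put
\[
\|v\|_*=\max_{1\le k\le N}2^{-k}\|v\|_{X^{2s}_{T_k}} .
\]
Then, whenever $\|a\|_{L^\infty}\le\|a_0\|_{L^\infty}$ and $\rho=1+a$,
\begin{gather}
\|\cB(\rho u_L\otimes v)\|_*+\|\cB(\rho v\otimes u_L)\|_*\le\tfrac18\|v\|_*,\label{absorb}\\
\|\cA(au_L)+\cB(\rho u_L\otimes u_L)\|_{X^{2s}_\infty}\le S .\label{source}
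\end{gather}
Moreover, $2^NS\le C\eta$ under \eqref{small1}, and $2^NS\le C\eta^{d/p}$ under \eqref{small2}.
\end{prop}

\begin{proof}
Suppose that $\|u_L\mathbf 1_{(T_{j-1},T_j]}\|_{M_\infty}\le3\ep_1$ for all $j$. By \eqref{bilinear} and causality, the $X^{2s}_{T_k}$ norms of the two terms in \eqref{absorb} are at most
\[
C\ep_1\sum_{j\le k}\|v\|_{X^{2s}_{T_j}}\le2C\ep_12^k\|v\|_* .
\]
We fix $\ep_1=\ep_1(d,p)$ so that this implies \eqref{absorb}.

Under \eqref{small1}, we have $\|u_L\|_{X^{2s}_\infty}+\|u_L\|_{M_\infty}\le C\eta$ by \eqref{heat} and \eqref{embed}. We take $N=1$ and $S=C\eta$.

Now assume \eqref{small2}. Write
\[
\eta_0=\|a_0\|_{L^\infty}+\|m_0^h\|_{\B\infty},\qquad K=\|m_0^d\|_{\B r},\qquad\bar r=\max(r,2).
\]
Then $\|u_L^h\|_{M_\infty}\le C\eta_0\le\ep_1$. The numbers $k_j=\|u_L^d\|_{L^2(2^j,2^{j+1};L^\infty)}$ satisfy $\sum_jk_j^{\bar r}\le CK^{\bar r}$, again by \eqref{heat} and \eqref{embed}. Whenever $k_j>\ep_1$, cut $[2^j,2^{j+1}]$ into at most $2(k_j/\ep_1)^2$ intervals on which the $L^2(L^\infty)$ norm of $u_L^d$ is at most $\ep_1$. Let the $T_k$, $0<k<N$, be the endpoints of all these intervals. This partition has the required property, and $N\le1+CK^{\bar r}$.

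By Lemma \ref{lem1}, the terms of \eqref{source} containing $a$ or $u_L^h$ are bounded by $C\eta_0(1+K)^2$. The remaining term is $\cB F$ with $F=(u_L^d)^2e_d\otimes e_d$, for which $\dive F=-2u_L^d(\dive_hu_L^h)\,e_d$. Using each of these two expressions, we find
\[
\|e^{(t-t')\Delta}\PP\dive F(t')\|_{L^p}\le C\min\Bigl\{K^2(t-t')^{-1+\frac1s}t'^{-\frac2s},\ K\eta_0(t-t')^{-\frac12+\frac1s}t'^{-\frac12-\frac2s}\Bigr\}.
\]
The geometric mean with exponents $1-\frac dp$ and $\frac dp$ is
\[
CK^{2-\frac dp}\eta_0^{\frac dp}(t-t')^{-\frac12}t'^{-\frac12-\frac1s}.
\]
Its integral over $(0,t)$ is a multiple of $t^{-1/s}$. So we may take $S=C(1+K)^2\eta_0^{d/p}$, and then $2^NS\le C\eta^{d/p}$ if $C_r$ is large.
\end{proof}

\begin{proof}[Proof of the existence part of Theorem \ref{thm1}]
We take $c_0\le\delta_p$. Let $R=4S$ and $K_1=\|u_L\|_{X^{2s}_\infty}+2^NR$, and set
\[
\cK=\bigl\{w=u_L+z:\ \dive z=0,\ \|z\|_*\le R,\ \|w\|_{Y_\infty}\le\Gamma(K_1)K_1\bigr\}.
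\]
This set is convex. It contains $u_L$, by Lemma \ref{lem4} with $\rho=1$ and zero drift. By Ascoli's theorem and lower semicontinuity of the norms, it is compact for the locally uniform convergence on $(0,\infty)\times\R^d$.

Let $w=u_L+z\in\cK$. Since $\frac12+\frac1s<1$, we have $w\in L^1_{loc}([0,\infty);W^{1,p})$. By the theory of DiPerna and Lions \cite{DL}, the transport equation with velocity $w$ and datum $\rho_0$ has a unique bounded solution $\rho$, and $\|a\|_{L^\infty}\le\|a_0\|_{L^\infty}$.

By Lemma \ref{lem2}, $u=u_L+v$ solves \eqref{lin} with initial momentum $m_0$ if and only if
\begin{equation}\label{veq}
v+\cA(av)+\cB(\rho w\otimes v)=-\cA(au_L)-\cB(\rho u_L\otimes u_L)-\cB(\rho z\otimes u_L).
\end{equation}
By \eqref{quarter}, \eqref{absorb} and \eqref{bilinear},
\[
\|\cA(av)+\cB(\rho w\otimes v)\|_*\le\bigl(\tfrac14+\tfrac18+C2^NR\bigr)\|v\|_*\le\tfrac12\|v\|_*
\]
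when $c_0$ is small. Thus \eqref{veq} has a unique solution $v\in X^{2s}_\infty$, and $\|v\|_*\le2(S+R/8)\le R$. Lemma \ref{lem4} then shows that $u\in\cK$.

The map $w\mapsto u$ is continuous on $\cK$. Indeed, let $w_n\to w$. Along a subsequence, $\rho_n$ converges weakly-$*$ and $u_n$ converges in $\cK$. By \eqref{dyadic}, $w_n$ and $u_n$ also converge in $L^2_{loc}([0,\infty)\times\R^d)$. So the limits solve \eqref{lin} with the same data, and they are identified by the two uniqueness statements above.

The Schauder--Tychonoff theorem provides a fixed point, which is a global weak solution of \eqref{INS}. It satisfies $\|u-u_L\|_{X^{2s}_\infty}\le2^NR$, and \eqref{bounds} follows.

Finally, under \eqref{small2}, $\|u_L^d\|_{X^{2s}_T}\to0$ as $T\to0$, because $r<\infty$. Hence, in both cases, Lemma \ref{lem4} gives
\begin{equation}\label{smalltime}
\lim_{T\to0}\|u\|_{Y_T}\le C\eta^{\frac dp}.
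\end{equation}
In particular, \eqref{class} holds if $c_0$ is small compared with $\ep_0$.
\end{proof}

\section{The uniqueness part of Theorem \ref{thm1}}\label{sec3}

Let $(\rho_1,u_1)$ be the solution constructed above. Let $(\rho_2,u_2)$ be a weak solution on $[0,T)$ with the same data and satisfying \eqref{class}. Put
\[
v=u_2-u_1,\qquad\varrho=\rho_2-\rho_1,\qquad D_t=\pa_t+u_1\cdot\na .
\]
For $0<t'\le t$, let $\phi_{t,t'}$ be the flow of $u_1$ from time $t'$ to time $t$. It is a measure preserving $C^1$ diffeomorphism. By \eqref{smalltime}, $t\|\na u_1(t)\|_{L^\infty}\le\frac12$ on some interval $(0,t_1]$. Therefore
\begin{equation}\label{flow}
\|D\phi_{t,t'}\|_{L^\infty}\le C_t(t/t')^{\frac12},
\end{equation}
where $C_t$ is nondecreasing in $t$ and $C_t=1$ for $t\le t_1$. Define
\[
\zeta(t)=\int_0^t\bigl(D\phi_{t,t'}\,(\rho_2v)(t')\bigr)\circ\phi_{t,t'}^{-1}\,dt' .
\]
For $t>0$, this field solves, in the sense of distributions,
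\begin{equation}\label{zeta}
D_t\zeta=\zeta\cdot\na u_1+\rho_2v .
\end{equation}
By \eqref{flow} and \eqref{dyadic},
\begin{equation}\label{zetabound}
\|\zeta(t)\|_{L^p}\le2C_t\int_0^t(t/t')^{\frac12}\|v(t')\|_{L^p}\,dt'\le CC_t\,t^{1-\frac1s}\|v\|_{X^s_t}.
\end{equation}

\begin{lem}\label{lem-rho}
We have $\varrho=-\dive\zeta$.
\end{lem}

\begin{proof}
The difference of the densities solves $D_t\varrho=-\dive(\rho_2v)$. Fix $t>0$ and $g\in C_c^\infty(\R^d)$. Test this equation on $[h,t]$ with $g_{t'}=g\circ\phi_{t,t'}$, which is constant along the flow. This gives
\[
\int\varrho(t)g\,dx=\int\varrho(h)g_h\,dx+\int_h^t\!\!\int\rho_2v\cdot\na g_{t'}\,dx\,dt' .
\]
By the chain rule and a change of variables, the last term tends to $\int\zeta(t)\cdot\na g\,dx$ as $h\to0$.

Since the initial densities agree, $\varrho(h)=-\dive\int_0^h(\rho_2u_2-\rho_1u_1)\,dt'$. By \eqref{dyadic} and \eqref{flow}, the first term on the right is $O(h^{1-\frac1s}\|\na g_h\|_{L^{p'}})=O(h^{\frac12-\frac1s})$. It tends to $0$.
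\end{proof}

\begin{prop}\label{prop-diff}
The difference of the velocities satisfies
\begin{equation}\label{diff}
v=-\cA\bigl(a_2v+\zeta\cdot\na u_1\bigr)-\cB\bigl(\rho_2u_2\otimes v+u_1\otimes(\zeta\cdot\na u_1)-\zeta\otimes D_tu_1\bigr).
\end{equation}
\end{prop}

\begin{proof}
Let $\Phi\in C_c^\infty([0,T)\times\R^d)$ be solenoidal. Subtracting the two weak formulations gives
\begin{equation}\label{sub}
\iint\Bigl(\rho_2v\cdot\pa_t\Phi+\rho_2(u_2\otimes v+v\otimes u_1):\na\Phi+v\cdot\Delta\Phi+\varrho\,u_1\cdot D_t\Phi\Bigr)=0 .
\end{equation}
By Lemma \ref{lem-rho},
\begin{equation}\label{ibp1}
\iint\varrho\,u_1\cdot D_t\Phi=\iint(\zeta\cdot\na u_1)\cdot D_t\Phi+\iint u_1\cdot(\zeta\cdot\na)D_t\Phi .
\end{equation}

Next we test the $j$-th component of \eqref{zeta} with $u_1\cdot\pa_j\Phi$ and sum over $j$. This is allowed because $u_1\in Y_T$. By \eqref{zetabound}, the boundary term at time $h$ is $O(h^{1-2/s})$, so it disappears as $h\to0$. Using $\pa_jD_t\Phi=D_t\pa_j\Phi+\pa_ju_1\cdot\na\Phi$, we obtain
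\begin{equation}\label{ibp2}
\iint u_1\cdot(\zeta\cdot\na)D_t\Phi=-\iint\bigl(\zeta\otimes D_tu_1+\rho_2v\otimes u_1\bigr):\na\Phi .
\end{equation}
All these integrals converge at $t=0$. Indeed, $\zeta/t$, $u_1$ and $tD_tu_1$ belong to $X^s_T$, and $t\na u_1$ is bounded, so \eqref{dyadic} applies.

Insert \eqref{ibp1} and \eqref{ibp2} into \eqref{sub}. The two terms $\rho_2v\otimes u_1$ cancel, and Lemma \ref{lem2} yields \eqref{diff}.
\end{proof}

\begin{proof}[Proof of the uniqueness part of Theorem \ref{thm1}]
In \eqref{diff}, write $\zeta\cdot\na u_1=(\zeta/t)\cdot(t\na u_1)$ and $\zeta\otimes D_tu_1=(\zeta/t)\otimes(tD_tu_1)$. Lemma \ref{lem1} and \eqref{quarter} give, for $\tau\le T$,
\begin{equation}\label{contr}
\|v\|_{X^s_\tau}\le\bigl(\tfrac14+C\|u_2\|_{X^s_\tau}\bigr)\|v\|_{X^s_\tau}+C\bigl(\|u_1\|_{Y_\tau}+\|u_1\|_{Y_\tau}^2\bigr)\|\zeta/t\|_{X^s_\tau}.
\end{equation}
For $\tau\le t_1$, \eqref{zetabound} gives $\|\zeta/t\|_{X^s_\tau}\le C\|v\|_{X^s_\tau}$. We choose $\ep_0$ and then $c_0$ small. By \eqref{class} and \eqref{smalltime}, the right side of \eqref{contr} is then at most $\frac12\|v\|_{X^s_\tau}$ for small $\tau$. So $v=0$ near $t=0$.

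Suppose now that $v=0$ on $(0,\tau_0)$ with $0<\tau_0<T$, and let $\tau=\tau_0+h$. In \eqref{contr} we may replace $u_2$ by $u_2\mathbf 1_{(\tau_0,\tau)}$, whose $X^s_\tau$ norm tends to $0$ with $h$. The first inequality in \eqref{zetabound} gives $\|\zeta/t\|_{X^s_\tau}\le C'h\|v\|_{X^s_\tau}$, with $C'$ independent of $h$. Hence $v=0$ on $(0,\tau)$ for small $h$.

It follows that $v=0$ on $(0,T)$. Then $\zeta=0$, and $\varrho=0$ by Lemma \ref{lem-rho}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $m_0=u_0+\PP(a_0u_0)$. By \eqref{embed},
\[
\|m_0-u_0\|_{\dot B^{-1+d/q}_{q,r}}\le C\|a_0\|_{L^\infty}\|u_0\|_{L^{d,r}} .
\]
Applying \eqref{embed} also to $u_0^h$ and $u_0^d$, we obtain \eqref{small2} with exponent $q$. The additional factor $1+\|u_0^d\|_{L^{d,r}}$ is absorbed in the exponential.

For the last assertion, recall that \cite{HPZ} uses $\rho^{-1}-1$ in place of $a$. The two quantities are comparable when they are small. Also $\max(r,2)\le2r$. Thus \eqref{HPZ}, with suitable constants, implies the hypothesis of the corollary.

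In both cases of \cite[Theorem 1.1]{HPZ}, the solution satisfies $t^{\frac1s-\frac1{2r}}u\in L^{2r}(\R^+;L^q)$ for some finite $q\ge\frac{dr}{r-1}$, where $s=\frac{2q}{q-d}\le2r$. By H\"older's inequality it satisfies \eqref{class} with exponent $q$, and the limit there is zero.
\end{proof}

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}\label{sec4}

Throughout this section, $\chi$ is a smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{Homogeneous solutions of the pressure equation}
Both theorems come from the operator $\dive(\rho^{-1}\na\cdot)$, which governs the pressure. Homogeneous solutions of the following type are classical in elliptic regularity theory; see Meyers \cite{M} and Piccinini and Spagnolo \cite{PS}.

\begin{lem}\label{lem-hom}
Let $n\ge2$, $\lambda>0$ and $\kappa(x)=\exp(\lambda x_1^2/|x|^2)$. There are $\gamma\in(0,1)$ and a smooth function $Y\not\equiv0$ on $\mathbb S^{n-1}$ such that $|x|^\gamma Y$ and $|x|^{2-n-\gamma}Y$ solve $\dive(\kappa\na P)=0$ in $\R^n\setminus\{0\}$. The number $\alpha=1-\gamma$ satisfies $\lambda/C_n\le\alpha\le C_n\lambda$ for $\lambda\le1$, and $\alpha\to1$ as $\lambda\to\infty$.
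\end{lem}

\begin{proof}
Let $\Lambda$ be the first positive eigenvalue of $-\dive(\kappa\na Y)=\Lambda\kappa Y$ on the sphere, and let $Y$ be an eigenfunction. Define $\gamma>0$ by $\gamma(\gamma+n-2)=\Lambda$. Separation of variables gives the two solutions.

Let $m(\lambda)=\int\kappa x_1^2/\int\kappa$, with integrals over the sphere. Poincar\'e's inequality and the test function $x_1$ give
\[
(n-1)e^{-\lambda}\le\Lambda\le m(\lambda)^{-1}-1 .
\]
We have $m(0)=1/n$, and $m(\lambda)\to1$ as $\lambda\to\infty$. The derivative $m'(\lambda)$ is the variance of $x_1^2$ for the probability measure proportional to $\kappa$, so it is positive and continuous. The claims now follow from $n-1-\Lambda=\alpha(n-1+\gamma)$.
\end{proof}

\subsection{Nonuniqueness}

\begin{proof}[Proof of Theorem \ref{thm2} (1)]
Apply Lemma \ref{lem-hom} with $n=d$ and $\lambda=\delta$. If $C_d$ is large, then $\delta\le\delta_{2d}$, $p\ge2d$ and $d/p<\alpha\le\frac12$.

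Let $P=|x|^\gamma Y$ and $V=\kappa\na P$. The field $V$ is solenoidal and homogeneous of degree $-\alpha$. Hence $V=\dive\Omega$, where $\Omega$ is the antisymmetric tensor $(x\otimes V-V\otimes x)/(d-1-\alpha)$. With $\chi_1=1-\chi(|x|)$, set
\[
U=\dive(\chi_1\Omega),\qquad\rho_0=\kappa^{-\chi_1}.
\]
Then $U$ is smooth and solenoidal, $\|a_0\|_{L^\infty}\le\delta$, and
\[
\rho_0U=\na(\chi_1P)+g\ \text{ with }g\in C_c^\infty,\qquad|\na^kU|\le C\langle x\rangle^{-\alpha-k},\qquad|\na\rho_0|\le C\langle x\rangle^{-1}.
\]
Moreover, $U\in L^p$ and $U\notin L^{2d}$.

We use the space $E$ and Lemma \ref{lem3} with the exponent $2d$ in place of $p$. For $0<\eta\le1$, let $\cK_0$ be the set of fields $w=\eta tU+z$ with $\dive z=0$ and $\|z\|_E\le1$. It is convex, and compact for the locally uniform convergence on $[0,1]\times\R^d$. Its elements are uniformly bounded and uniformly Lipschitz in $x$. Thus the density $\rho$ obtained by transporting $\rho_0$ with $w$ satisfies $|\rho-\rho_0|\le C\langle x\rangle^{-1}$. Consequently
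\[
f=-\eta\bigl(g+(\rho-\rho_0)U+t\rho\,w\cdot\na U-t\Delta U\bigr)
\]
satisfies $|f|\le C\eta\langle x\rangle^{-1}$, and $\|f\|_{L^\infty(L^{2d})}\le C\eta$.

Let $y$ be the solution given by Lemma \ref{lem3}. For small $\eta$, the map $w\mapsto\eta tU+y$ sends $\cK_0$ into itself. It is continuous: if $w_n\to w$, then $\rho_n\to\rho$ locally uniformly, and any weak limit of $y_n$ is identified by the uniqueness in Lemma \ref{lem3}.

Let $u=\eta tU+y$ be a fixed point. Then
\[
\rho(\pa_t+u\cdot\na)(\eta tU)-\Delta(\eta tU)=\eta\na(\chi_1P)-f,
\]
so $\rho(\pa_tu+u\cdot\na u)-\Delta u$ is a gradient. Therefore $(\rho,u)$ solves \eqref{INS}, with $u(0)=0$ and $u\in L^\infty(L^p\cap W^{1,\infty})$. For $t>0$ we have $u(t)\ne0$, since $y(t)\in L^{2d}$ and $U\notin L^{2d}$.
\end{proof}

\subsection{The data for norm inflation}
The idea is as follows. Both $\rho_0$ and $u_0$ oscillate with wavelength $\ep$, and their product has no mean. On the time scale $\ep^2$, viscosity correlates the oscillations and creates a mean flow. The pressure carries this flow to the axis of a singular density profile, where it is amplified. We shall detect the amplification with a single test field.

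Write $x=(x',x'')\in\R^2\times\R^{d-2}$, and omit $x''$ if $d=2$. Let $\na^\perp=(-\pa_2,\pa_1,0,\dots,0)$. Apply Lemma \ref{lem-hom} in the variable $x'$, with $n=2$. If $\theta$ is the polar angle, then $(\kappa Y')'=-\gamma^2\kappa Y$. Hence the functions
\[
P=|x'|^{-\gamma}Y(\theta),\qquad h=-\gamma^{-1}|x'|^{-\gamma}\kappa Y'(\theta)
\]
satisfy $\na^\perp h=\kappa\na P$. This field never vanishes, because $Y$ and $Y'$ have no common zero.

The functions $1,\xi^\alpha,\dots,\xi^{\alpha+d-1}$ are linearly independent on $(1,2)$. We may therefore choose a smooth $\psi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, such that
\begin{equation}\label{moments}
\int\psi'(\xi)\,\xi^{\alpha+j}\,d\xi=0\qquad\text{for }0\le j<d .
\end{equation}
Fix also a nonzero $\beta_0\in C_c^\infty(\{1<|x'|<2\})$ with $0\le\beta_0\le\min(\lambda,\frac12)$.

Given $R\ge2$, $0<\ep\le\ell\le\frac12$ and $A>0$, let
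\begin{gather*}
\omega=\psi\Bigl(\frac{|x'|}\ell\Bigr)\chi\Bigl(\frac{|x'|}R\Bigr)\chi\Bigl(\frac{|x''|}R\Bigr),\qquad
\tilde\omega=\Bigl(1-\chi\Bigl(\frac{2|x'|}\ell\Bigr)\Bigr)\chi\Bigl(\frac{|x'|}{2R}\Bigr)\chi\Bigl(\frac{|x''|}{2R}\Bigr),\\
\beta=\beta_0(x')\chi\Bigl(\frac{2|x''|}R\Bigr),\qquad\vartheta=\frac h\ep .
\end{gather*}
Thus $\tilde\omega=1$ on $\supp\omega$, while $\omega=1$ and $\na\omega=0$ on $\supp\beta$. The data are
\begin{equation}\label{data}
\begin{gathered}
\rho_0^{-1}=\kappa^{\tilde\omega}(1+\beta\cos\vartheta),\\
u_0=A\ep\na^\perp\Bigl(\tfrac12\beta\sin2\vartheta+\tfrac12\beta^2\bigl(\sin\vartheta+\tfrac13\sin3\vartheta\bigr)\Bigr).
\end{gathered}
\end{equation}
Then $a_0,u_0\in C_c^\infty$, $\dive u_0=0$ and $\frac23e^{-\lambda}\le\rho_0\le2$. If $\lambda=\delta/2\le\frac12$, then $\|a_0\|_{L^\infty}\le\delta$. Up to errors that are $O(A\ep)$ in $L^\infty$ and supported in $\supp\beta$,
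\begin{equation}\label{leading}
u_0=A\beta\cos2\vartheta\,(1+\beta\cos\vartheta)\na^\perp h,\qquad\rho_0u_0=A\beta\cos2\vartheta\,\na P .
\end{equation}

From now on, $C$ may depend on $\lambda$, on the fixed profiles and on the exponents of the function spaces. The constant $C_R$ may also depend on $R$. Neither depends on $\ep$, $\ell$ or $A$.

\begin{lem}\label{lem-data}
For $1<p<\infty$, we have $\|u_0\|_{\B1}+\|\rho_0u_0\|_{\B1}\le C_RA\ep^{1-\frac dp}$.
\end{lem}

\begin{proof}
Let $f$ be $u_0$ or $\rho_0u_0$. By \eqref{data}, \eqref{leading} and $\na h\neq0$, we can write $f=A\ep(\dive G_1+G_2)$, where $G_1$ and $G_2$ are uniformly bounded and supported in $\supp\beta$. Also $|\na^kf|\le CA\ep^{-k}$. By Bernstein's inequalities,
\[
\|\dot\Delta_jf\|_{L^p}\le C_RA\min\Bigl\{\ep2^j+\ep\min\bigl(1,2^{jd(1-\frac1p)}\bigr),\ (\ep2^j)^{-d}\Bigr\}.
\]
Multiply by $2^{j(-1+d/p)}$ and sum over $j$.
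\end{proof}

The test field is the solenoidal field
\[
\Psi=\Psi_1+\Psi_2,\qquad\Psi_1=\na^\perp(\omega h),\qquad\Psi_2=\ep\na^\perp(\beta\sin\vartheta).
\]
It is chosen so that $\rho_0\Psi$ is almost a gradient. Indeed, $\rho_0(\omega+\beta\cos\vartheta)\na^\perp h=\omega\na P$. Hence
\begin{equation}\label{almost}
\rho_0\Psi=\na(\omega P)+\varphi+e+\ep e_1,
\end{equation}
where $e_1=\rho_0\sin\vartheta\,\na^\perp\beta$ and $\varphi+e=\kappa^{-1}h\na^\perp\omega-P\na\omega$. Here $\varphi$ collects the terms in which the derivative falls on $\psi$, and $e$ collects the others. Both vanish on $\supp\beta$.

We have $|e|\le CR^{-1}|x'|^{-\gamma}$, and $e$ is supported in $\{|x'|,|x''|\le2R\}$. Writing $W=R^{d-2}$ and recalling that $\gamma<1$, we get
\begin{equation}\label{ebound}
\|e\|_{L^2}\le CR^{-\gamma}W^{\frac12}.
\end{equation}

Next, $\varphi=\ell^{-1-\gamma}\varphi_0(x'/\ell)\chi(|x''|/R)$ for a fixed $\varphi_0\in C_c^\infty(\R^2)$. By \eqref{moments}, all moments of $\varphi_0$ of order less than $d$ vanish. So $\varphi_0$ is a sum of derivatives of order $d$ of test functions, and for $1<q\le\infty$,
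\[
\|\dot\Delta_j\varphi\|_{L^{q'}}\le C_R\,\ell^{\alpha-\frac2q}\min\{(2^j\ell)^d,(2^j\ell)^{-1}\}.
\]
Consequently,
\begin{equation}\label{phibound}
\|\varphi\|_{\dot B^{-\nu}_{q',1}}\le C_R\,\ell^{\alpha-\frac2q+\nu}\qquad\text{for }0\le\nu<d .
\end{equation}

\subsection{The lower bound for the solution}

\begin{prop}\label{prop-low}
Fix $\lambda>0$. There are $\tau\in(0,1)$, $R\ge2$ and $\mu_0>0$ with the following property. Assume that
\[
\mu:=A\ep+\ep\ell^{-1-\gamma}+A\ep^2\ell^{-2-\gamma}\le\mu_0 .
\]
Then every finite energy solution with the data \eqref{data} satisfies, for a.e.\ $t\in(\tau\ep^2,2\tau\ep^2)$,
\begin{equation}\label{low}
\|u(t)\|_{\dot B^\nu_{q,\infty}}\ge cA\,\ell^{-\alpha+\frac2q-\nu}\qquad\text{for }1<q\le\infty,\ 0\le\nu<d,
\end{equation}
where $c>0$ does not depend on $\ep$, $\ell$ or $A$.
\end{prop}

\begin{proof}
We assume $\mu\le1$ and $t\le2\tau\ep^2$. All constants below are independent of $\tau$. From \eqref{data},
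\[
\|u_0\|_{L^2}+\ep\|\na u_0\|_{L^2}\le CAW^{\frac12},\qquad\|\na u_0\|_{L^\infty}\le CA\ep^{-1}.
\]
By \cite{DL}, $\rho$ is a renormalized solution of the transport equation and has the same bounds as $\rho_0$. The energy inequality then gives
\begin{equation}\label{energy}
\|u\|_{L^\infty_t(L^2)}+\|\na u\|_{L^2_t(L^2)}\le CAW^{\frac12}.
\end{equation}

\emph{Step 1. The velocity stays close to $u_0$.} Start from the energy inequality divided by $2$. Subtract the momentum equation tested with $u_0$, and add the density equation tested with $|u_0|^2/2$. For a.e.\ $t$, this gives
\begin{align*}
\tfrac12\|\sqrt\rho\,(u-u_0)(t)\|_{L^2}^2&\le\int_0^t\!\!\int\bigl(\na u:\na u_0-|\na u|^2-\rho u\otimes(u-u_0):\na u_0\bigr)\\
&\le\tfrac t4\|\na u_0\|_{L^2}^2+Ct\|\na u_0\|_{L^\infty}\|u_0\|_{L^2}^2 .
\end{align*}
Since $A\ep\le1$, we conclude that
\begin{equation}\label{close}
\|u(t)-u_0\|_{L^2}\le C\sqrt\tau AW^{\frac12}.
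\end{equation}

\emph{Step 2. The basic identity.} Test the momentum equation with $\Psi$. Use \eqref{almost}, the condition $\dive u=0$, and the fact that $u_0\cdot(\varphi+e)=0$. For a.e.\ $t$,
\begin{equation}\label{identity}
\begin{split}
\int u(t)\cdot\varphi={}&\int_0^t\!\!\int u\cdot\Delta\Psi_2-\int u(t)\cdot e-\ep\int(u(t)-u_0)\cdot e_1-\int_0^t\!\!\int\na u:\na\Psi_1\\
&+\int_0^t\!\!\int\rho u\otimes u:\na\Psi-\int(\rho(t)-\rho_0)u(t)\cdot\Psi .
\end{split}
\end{equation}
Call the terms on the right $I_1,\dots,I_6$.

\emph{Step 3. The error terms.} By \eqref{energy} and \eqref{ebound}, $|I_2|\le CAWR^{-\gamma}$ and $|I_3|\le C_RA\ep$. Since $\|\na\Psi_1\|_{L^2}\le C_R\ell^{-1-\gamma}$, we have $|I_4|\le C_RA\ep\ell^{-1-\gamma}$. Next,
\[
L:=\|\na\Psi\|_{L^\infty}+\bigl\||\Psi||\na\rho_0|\bigr\|_{L^\infty}\le C(\ep^{-1}+\ell^{-2-\gamma}),
\]
so $|I_5|\le C_RA^2\ep^2L$.

The bounded function $b=\rho-\rho_0$ vanishes at $t=0$. By renormalization, it satisfies $\pa_tb^2+\dive(b^2u)=-2b\,u\cdot\na\rho_0$. Testing with $|\Psi|^2$ gives
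\[
\frac d{dt}\|b\Psi\|_{L^2}^2\le CL\|u\|_{L^2}\|b\Psi\|_{L^2}.
\]
Hence $\|b\Psi\|_{L^2}\le C_RA\ep^2L$, and $|I_6|\le C_RA^2\ep^2L$. Altogether,
\[
|I_2|+\dots+|I_6|\le CAWR^{-\gamma}+C_RA\mu .
\]

\emph{Step 4. The main term.} On $\supp\beta$,
\[
\ep^2\Delta\Psi_2=-\beta\cos\vartheta\,|\na h|^2\na^\perp h+O(\ep).
\]
As a function of $\vartheta$, the trigonometric polynomial $\cos\vartheta\cos2\vartheta\,(1+\beta\cos\vartheta)$ has mean $\beta/4$. Its other modes contribute $O(\ep)$ to the integral below, by an integration by parts, since $\na h\ne0$. Thus \eqref{leading} gives
\[
\Bigl|\ep^2\int u_0\cdot\Delta\Psi_2+c_1AW\Bigr|\le C_RA\ep,\qquad c_1=\frac1{4W}\int\beta^3|\na h|^4\,dx>0 .
\]
The constant $c_1$ does not depend on $R$. By \eqref{close} and $\|\Delta\Psi_2\|_{L^2}\le C\ep^{-2}W^{1/2}$,
\[
-I_1\ge t\ep^{-2}AW(c_1-C\sqrt\tau)-C_RA\ep .
\]

We choose $\tau$ so that $C\sqrt\tau\le c_1/4$. Then we choose $R$ so that $CR^{-\gamma}\le c_1\tau/4$, and finally $\mu_0$ small. For $t\ge\tau\ep^2$, identity \eqref{identity} yields
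\[
-\int u(t)\cdot\varphi\,dx\ge\tfrac14c_1\tau WA .
\]
Together with \eqref{phibound} and duality, this proves \eqref{low}.
\end{proof}

\subsection{The choice of the parameters}
In each case below we let $\ep\to0$ and take $t_0=\tau\ep^2$. We use the embedding $L^q\subset\dot B^0_{q,\infty}$. If $\ell=\ep^{1/3}$, then $\mu\le2A\ep+\ep^{1/3}$.

\begin{proof}[Proof of Theorem \ref{thm2} (2)]
Take $\lambda=\delta/2$. By Lemma \ref{lem-hom}, $p>6d/\alpha$ if $C_d$ is large. Let $\ell=\ep^{1/3}$ and $A=\ep^{-1+\alpha/6}$, so that $\mu\to0$. By Lemma \ref{lem-data}, the norms in \eqref{tiny} are $O(\ep^{\frac\alpha6-\frac dp})$, which tends to $0$. By \eqref{low} with $q=\infty$ and $\nu=0$,
\[
t^{\frac12}\|u(t)\|_{L^\infty}\ge c\,\ep A\ell^{-\alpha}=c\,\ep^{-\frac\alpha6}\longrightarrow\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
First let $p>d$. Choose $\lambda$ so large that $k=\alpha-\frac2p>0$. Take $\ell=\ep^{1/3}$ and $A=\ep^{-1+d/p}\ell^{k/2}$. Then $\mu\to0$, and the norms in \eqref{tiny} are $O(\ell^{k/2})$. By \eqref{low} with $q=p$ and $\nu=0$,
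\[
t^{\frac12(1-\frac dp)}\|u(t)\|_{L^p}\ge c\,\ell^{-k/2}.
\]

Now let $2<p\le d$ and $\nu=\frac dp-1$. Since $p>2$, and $\gamma\to0$ as $\lambda\to\infty$, we can choose $\lambda$ so that $k=\alpha-\frac2p-2\gamma\nu>0$. Take $\ep=\ell^{1+2\gamma}$ and $A=\ep^\nu\ell^{k/2}\le1$. Then $\mu\le\ep+\ell^\gamma+\ell^{3\gamma}\to0$, and the norms in \eqref{tiny} are again $O(\ell^{k/2})$. By \eqref{low} with $q=p$,
\[
\|u(t)\|_{\B\infty}\ge c\,\ell^{-k/2}.
\]

In both cases the theorem follows, with $\rho_*=\frac23e^{-\lambda}$.
\end{proof}

\appendix
\section{Besov spaces}

We refer to \cite[Chapter 2]{BCD}. If $(\dot\Delta_j)_{j\in\mathbb Z}$ denotes the homogeneous Littlewood--Paley decomposition, then $\|f\|_{\dot B^\nu_{p,r}}=\|(2^{j\nu}\|\dot\Delta_jf\|_{L^p})_j\|_{\ell^r}$. The projector $\PP$ is bounded on these spaces. Bernstein's inequalities state that, for $1\le p\le q\le\infty$,
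\[
\|\na^k\dot\Delta_jf\|_{L^q}\le C2^{j(k+\frac dp-\frac dq)}\|f\|_{L^p},\qquad\|\dot\Delta_jf\|_{L^p}\le C2^{-jk}\|\na^kf\|_{L^p}.
\]
For $\nu>0$, \cite[Theorem 2.34]{BCD} gives
\begin{equation}\label{heat}
\|f\|_{\dot B^{-\nu}_{p,r}}\simeq\bigl\|t^{\frac\nu2}\|e^{t\Delta}f\|_{L^p}\bigr\|_{L^r(\R^+;dt/t)}.
\end{equation}
Since $\|e^{t\Delta}f\|_{L^p}$ is nonincreasing in $t$, the right side is equivalent to the corresponding $\ell^r$ norm over the times $t=2^j$. Finally, Bernstein's inequalities and real interpolation give, for $1\le p<d<q<\infty$,
\begin{equation}\label{embed}
\dot B^{-1+\frac dp}_{p,r}\subset L^{d,r}\subset\dot B^{-1+\frac dq}_{q,r}\subset\dot B^{-1}_{\infty,r}.
\end{equation}

\end{document}
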